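\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\mi}{mi}
\DeclareMathOperator{\mx}{mx}
\DeclareMathOperator{\lele}{ll}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mA}{\mathbb A}
\newcommand{\mC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}

\title{A Dichotomy for Towers of Finite Sets and Dense Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finite-domain CSPs and temporal CSPs both have a complexity dichotomy, and the two kinds of tractability have different sources. We show that they can be nested to any depth. A tower is built by repeatedly attaching a finite set or a copy of $(\Q;<)$ above each tuple of elements constructed earlier. We prove the tractability conjecture of Bodirsky and Pinsker for every first-order reduct of a tower that retains the projections to the earlier levels. In particular, in every dimension, a structure definable with ordered atoms has a CSP in P or NP-complete as soon as its signature can test atoms for equality. One algorithm, cohomological consistency over a finite sample, solves all the tractable cases. The proof shows that the correctness of this algorithm lifts through finite quotients and through linearly ordered quotients.
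\end{abstract}

\section{Introduction}

For a structure $\mA$ with finite relational signature, $\Csp(\mA)$ asks whether a given finite set of atomic constraints can be satisfied in $\mA$. If $\mA$ is finite, this problem is in P or NP-complete by the theorem of Bulatov and Zhuk~\cite{Bul,Zhuk}. Bodirsky and Pinsker conjectured the same for all first-order reducts of finitely bounded homogeneous structures, with an explicit algebraic border~\cite{BPP,BaP}.

Bodirsky and Mottet~\cite{BM} transferred finite-domain tractability to this setting by means of canonical polymorphisms, and used the transfer to classify the reducts of unary structures. They observed that it misses the tractable \emph{temporal} CSPs, that is, the tractable reducts of $(\Q;<)$ found by Bodirsky and K\'ara~\cite{BK}. They also named the structures definable with atoms~\cite{KKOT} as a more ambitious target. Over ordered atoms that class contains both the finite and the temporal templates, and the main difficulty is to understand how the two interact.

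Our first result classifies these structures under one assumption on the signature. Let $\Lambda$ be a finite set and $d\geq1$. We call a relation on $\Lambda\times\Q^d$ \emph{definable} if it is invariant under the coordinatewise action of $\Aut(\Q;<)$.

\begin{thm}\label{thm:atoms}
Let $\mA$ be a finite-signature structure whose domain is a definable subset of $\Lambda\times\Q^d$ and whose relations are definable. Suppose that $\mA$ contains, for all $i,k\leq d$, the relation stating that the $i$th rational entry of one element equals the $k$th rational entry of another. Then $\Csp(\mA)$ is in P or NP-complete.
\end{thm}

This is the two-level case of a more general theorem. A \emph{tower} has finitely many sorts. Each sort is obtained by attaching a \emph{fibre} above every tuple of \emph{parents} from earlier sorts. A fibre is a finite set or a copy of $(\Q;<)$, and the choice may depend on the type of the parents. A \emph{tower template} is a first-order reduct of a tower that retains the sorts and the parent maps. It need not contain any order relation. Precise definitions are in Section~\ref{sect:towers}.

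\begin{thm}\label{thm:main}
Let $\mA$ be a tower template with finite signature. If the model-complete core of $\mA$ has a pseudo-Siggers polymorphism, then $\Csp(\mA)$ is in P. Otherwise it is NP-complete.
\end{thm}

This is the border predicted by the conjecture. The following are examples, in some cases after naming quotients as new sorts.
\begin{enumerate}
\item Towers with one sort give all finite and all temporal templates. We use the known theory of both cases and do not reprove it.
\item Several independent copies of $(\Q;<)$ give the expansions of algebraic powers of $(\Q;<)$, classified in~\cite{BJMMS}. Pairs of rationals give the expansions of Allen's interval relations.
\item Copies of $(\Q;<)$ above a finite set give the finite-on-top-of-temporal templates. Their definability in fixed-point logic was recently determined by Bodirsky and Grzywaczyk~\cite{BG}.
\item Further examples are the expansions of lexicographic powers of $(\Q;<)$ with their convex equivalence relations, finite covers of tuples of atoms, and arbitrary nestings of all these constructions. For instance, a finite-domain variable may be attached to a pair of time points and may in turn select one of several further time lines.
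\end{enumerate}

The algorithm restricts $\mA$ to a sample of polynomial size, in the sense of~\cite{BMT}, and runs the cohomological consistency procedure of \'O~Conghaile~\cite{OC}. Consistency methods on samples were applied to temporal CSPs in~\cite{Mot,ZhukS,BG}. Zhuk recently proved that cohomological consistency solves every tractable finite-domain CSP~\cite{ZhukU}. That theorem cannot be applied directly to the sample, which grows with the input and need not have a Siggers polymorphism.

We prove correctness by fixing the levels of the tower one after another. Choosing a solution for one level first does not work, since it may fail to extend to the later levels. We therefore solve auxiliary instances whose solutions are maps that transform \emph{all} surviving partial solutions simultaneously. Section~\ref{sect:finite} does this for finite fibres. It uses the retraction technique of Mar\'oti~\cite{Mar}, together with a Ramsey argument that handles the infinite levels. Section~\ref{sect:order} treats ordered fibres. There each step of a greedy procedure in the style of~\cite{BK} becomes an instance with two-element fibres, to which Section~\ref{sect:finite} applies.

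We do not settle the full conjecture, nor its restriction to all structures definable with ordered atoms: the proof needs the parent maps.

\section{Notation and Tools}

We follow~\cite{Book} for polymorphisms, clones and $\omega$-categorical structures. Every $\omega$-categorical structure is homomorphically equivalent to a \emph{model-complete core}, which is unique up to isomorphism. In such a core every endomorphism agrees on each finite set with an automorphism. An equivalent condition is that for every endomorphism $g$ and finite set $X$, there is an endomorphism $g'$ such that $g'g$ is the identity on $X$~\cite[Section 4.5]{Book}.

An operation $f$ \emph{fixes} a set $Z$ if $f(z,\dots,z)=z$ for all $z\in Z$. It is \emph{idempotent} if it fixes its domain. An operation $s$ is \emph{pseudo-Siggers} in a clone if the clone contains unary $u,v$ with
\begin{equation}\label{eq:sig}
u\,s(x,y,x,z,y,z)=v\,s(y,x,z,x,z,y).
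\end{equation}
It is \emph{Siggers} if this holds with $u=v=\mathrm{id}$.

\begin{thm}[\cite{BaP}]\label{thm:bap}
Let $\mA$ be an $\omega$-categorical model-complete core with finite signature. If $\mA$ has no pseudo-Siggers polymorphism, then $\Csp(\mA)$ is NP-hard. If it has one, then for every finite $Z$ there are polymorphisms $s,u,v$ that satisfy \eqref{eq:sig} and fix $Z$.
\end{thm}

We also use the compactness lemma from~\cite{BaP}: a closed oligomorphic clone in which \eqref{eq:sig} can be satisfied on every finite set has a pseudo-Siggers operation.

The group $\Aut(\Q;<)$ is extremely amenable, and extreme amenability is preserved by products and group extensions; see~\cite{KPT}. We need two consequences.

\begin{thm}[\cite{KPT,BPcan}]\label{thm:ramsey}
Let an extremely amenable group $G$ act continuously on a countable set $X$.
\begin{enumerate}
\item Let $Y\subseteq X$ be finite, let $O$ be an orbit of $k$-tuples, and let $m\geq1$. There is a finite $\Gamma\subseteq G$ such that for every $m$-colouring of $O$, some $g\in\Gamma$ makes $g(O\cap Y^k)$ monochromatic.
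\item Let $H$ be an oligomorphic group on $X'$ and $f\colon X\to X'$. Then the closure of $HfG$ contains a \emph{canonical} function, that is, one that maps each $G$-orbit of tuples into a single $H$-orbit.
\end{enumerate}
\end{thm}

A \emph{cube term} is a term $c$ such that for each argument position $i$, some identity $c(w_1,\dots,w_m)=y$ holds with $w_1,\dots,w_m\in\{x,y\}$ and $w_i=x$. A \emph{blocker} is a pair of non-empty subuniverses $C\subsetneq D$ such that every term $f$ has a position with $f(D,\dots,D,C,D,\dots,D)\subseteq C$.

\begin{thm}\label{thm:alg}
For finite idempotent algebras the following hold.
\begin{enumerate}
\item An algebra has a Siggers term if and only if its clone has no homomorphism to the projections. This holds if and only if no subalgebra maps onto a two-element algebra of projections. The property is preserved by finite products (see~\cite{Sig} and~\cite[Section 4]{BM}).
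\item An algebra has a cube term if and only if it has no blocker~\cite{MMM}.
\end{enumerate}
\end{thm}

Finally, fix increasing maps $\alpha,\beta,\gamma\colon\Q\to\Q$ with $\alpha(x)<\beta(x)<\gamma(x)<\alpha(x')$ for all $x<x'$. Put
\[
\mi(x,y)=\begin{cases}\alpha(x)&x=y\\ \beta(y)&x>y\\ \gamma(x)&x<y\end{cases}
\qquad
\mx(x,y)=\begin{cases}\alpha(\min(x,y))&x\neq y\\ \beta(x)&x=y.\end{cases}
\]
Let $\lele$ be a binary injection on $\Q$ with the following order on its values. The pairs with $x\leq0$ come first, ordered lexicographically by $(x,y)$. The pairs with $x>0$ follow, ordered lexicographically by $(y,x)$. The \emph{dual} of $f$ is $-f(-x,-y)$.

\begin{thm}[\cite{BK}; see {\cite[Chapter 12]{Book}} for this form]\label{thm:bk}
Let $\cD$ be a closed clone on $\Q$ that contains $\Aut(\Q;<)$ and a pseudo-Siggers operation, but no constant operation. Then $\cD$ contains one of $\min$, $\mi$, $\mx$, $\lele$ or the dual of one of them.
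\end{thm}

\section{Towers}\label{sect:towers}

\begin{defi}
A \emph{tower} consists of disjoint sorts $S_1,\dots,S_n$ and groups $G_i$ acting on $S_1\cup\dots\cup S_i$, where $G_0$ is trivial. They are constructed as follows. Let $P_i$ be a finite product of earlier sorts; repetitions and the empty product are allowed. For $p\in P_i$, let $F_p$ be $\Q$ or a finite, possibly empty, set that depends only on the $G_{i-1}$-orbit of $p$. Then
\[S_i=\{(p,x)\mid p\in P_i,\ x\in F_p\}.\]
The group $G_i$ consists of all extensions of elements $g\in G_{i-1}$ by $(p,x)\mapsto(gp,\alpha_p x)$. Here $\alpha_p$ is any element of $\Aut(\Q;<)$ if $F_p=\Q$, and is the identity otherwise. We write $G=G_n$.

A \emph{tower template} is a structure on $S_1\cup\dots\cup S_n$ each of whose relations is a $G$-invariant subset of a product of sorts. It must contain the sorts and the graphs of the \emph{parent maps} $(p,x)\mapsto p_l$.
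\end{defi}

We call $x$ the \emph{coordinate} of $(p,x)$, and $\{p\}\times F_p$ its \emph{fibre}. Its \emph{kind} is the pair formed by its sort and the orbit of $p$. An \emph{address} is a possibly empty composition of parent maps, and the images of an element under addresses are its \emph{ancestors}. An element is determined by the coordinates of its boundedly many ancestors.

By induction on the sorts, two tuples lie in the same $G$-orbit exactly when matching their ancestors address by address gives a well-defined bijection that preserves the coordinates in finite fibres and the order inside each infinite fibre. Hence $G$ is oligomorphic, there are finitely many kinds, and the orbit of a tuple is determined by the orbits of its pairs. Each $G_i$ is an extension of $G_{i-1}$ by a power of $\Aut(\Q;<)$, so $G$ is extremely amenable.

Given $\alpha\in\Aut(\Q;<)$ and a set of kinds, applying $\alpha$ to the rational coordinates of all ancestors of those kinds defines an element of $G$. Taking all kinds shows that tower templates are definable with ordered atoms. In particular they are in the scope of the conjecture.

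The next lemma uses the method of~\cite{MP}.

\begin{lem}\label{lem:core}
The model-complete core of a tower template is isomorphic to a tower template.
\end{lem}
\begin{proof}
Among the tower templates homomorphically equivalent to the given one, choose $\mA$ so that its tower has the fewest orbits of pairs. Let $\mC$ be its model-complete core, with homomorphisms $\rho\colon\mA\to\mC$ and $\iota\colon\mC\to\mA$. Take a canonical function in the closure of $G\iota\rho G$. Let $e$ be a power of it that acts idempotently on the orbits of pairs, and hence on all orbits. Call a tuple \emph{stable} if $e$ maps it into its own orbit. The image of every tuple under $e$ is stable.

If $p\in P_i$ is stable, then $e$ induces a map $F_p\to F_{e(p)}=F_p$. If $F_p$ is finite, this map is idempotent under composition and depends only on the orbit of $p$; let $F'_p$ be its image. If $F_p=\Q$, the map is increasing throughout the orbit of $p$ or constant throughout it. Let $F'_p$ be $\Q$ in the first case and $\{0\}$ in the second.

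Induction on the sorts, using the description of orbits, shows that the sets $F'_p$ define a tower $T'$ inside the original one. It also shows that all tuples of $T'$ are stable, and that $G$ moves every stable tuple into $T'$. The orbits of $T'$ are the traces of the stable orbits. So the substructure of $\mA$ on $T'$ is a tower template, and $\mA$ maps homomorphically to it by compactness. By the choice of $\mA$, all tuples are stable.

Thus $e$ agrees on each finite set $X$ with an element of $G$. It also agrees on $X$ with a product of maps from $G\iota\rho G$. Hence there are homomorphisms $\rho_X\colon\mA\to\mC$ and $\iota_X\colon\mC\to\mA$ such that $\iota_X\rho_X$ is the identity on $X$. For an endomorphism $g$ of $\mA$, the map $\rho g\iota_X$ agrees on $\rho_X(X)$ with some $\delta\in\Aut(\mC)$. Then $\iota_X\delta^{-1}\rho g$ is the identity on $X$. So $\mA$ is a model-complete core.
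\end{proof}

\section{Consistent Systems}

\subsection{Definition and constructions}

An \emph{instance} has a finite set of variables, a domain $D_v$ for each variable $v$, and a finite set of constraints. An $n$-ary \emph{operation} of the instance is a family of maps $f_v\colon D_v^n\to D_v$ that sends any $n$ satisfying assignments of a constraint to a satisfying assignment. We usually omit the index $v$. Below, $h$ is always at least the arity of the constraints.

\begin{defi}
An \emph{$h$-system} $\Sigma$ assigns to each set $W$ of at most $h$ variables a non-empty \emph{finite} set $\Sigma(W)$ of assignments to $W$ that satisfy the constraints inside $W$, subject to two conditions.
\begin{enumerate}
\item For $U\subseteq W$, restriction maps $\Sigma(W)$ onto $\Sigma(U)$.
\item For every $W$ and $a\in\Sigma(W)$, there are integer weightings $\lambda_U\colon\Sigma(U)\to\mathbb Z$ for all $|U|\leq h$ such that $\lambda_{U'}$ is the marginal of $\lambda_U$ whenever $U'\subseteq U$, and $\lambda_W$ is the indicator function of $a$.
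\end{enumerate}
\end{defi}

For finite domains, an $h$-system exists precisely when cohomological $h$-consistency accepts~\cite{OC}.

\begin{lem}\label{lem:sys}\leavevmode
\begin{enumerate}
\item A finite union of $h$-systems is an $h$-system.
\item \emph{(Conditioning.)} Let $a\in\Sigma(W_0)$. The restrictions to $W$ of the extensions of $a$ in $\Sigma(W\cup W_0)$ form an $(h-|W_0|)$-system $\Sigma_a$.
\item \emph{(Transport.)} Let $\Sigma^1,\dots,\Sigma^n$ be $h$-systems for $I$, and let $J$ be an instance. Suppose that each variable $z$ of $J$ has a set $\pi(z)$ of at most $m$ variables of $I$ and a map $\varphi_z\colon\prod_l\Sigma^l(\pi(z))\to D_z$. For a set $W$ of variables of $J$, let $\Sigma(W)$ be the image of $\prod_l\Sigma^l(\bigcup_{z\in W}\pi(z))$ under these maps. If these assignments satisfy the constraints of $J$, then $\Sigma$ is an $\lfloor h/m\rfloor$-system.
\end{enumerate}
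\end{lem}
\begin{proof}
The first item is immediate, and so is condition (1) in the other two. For conditioning, take the weightings for an extension of $a$ in $\Sigma(W\cup W_0)$. Restrict $\lambda_{U\cup W_0}$ to the extensions of $a$ and take its marginal on $U$. For transport, choose a preimage of the given assignment. Take the product of the weightings for its $n$ components and push it forward.
\end{proof}

In particular, applying an operation of an instance to $h$-systems gives an $h$-system.

\begin{thm}[Zhuk~\cite{ZhukU}]\label{thm:zhuk}
For every finite structure with finite signature and a Siggers polymorphism, there is a $k$ such that every instance of its CSP with a $k$-system has a solution.
\end{thm}

\begin{cor}\label{cor:zhuk}
For every $M$ there is a $k$ with the following property. An instance with binary constraints and domains of size at most $M$ has a solution if it has an idempotent Siggers operation and a $k$-system.
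\end{cor}
\begin{proof}
Form the product of the finitely many algebras with one idempotent Siggers operation on at most $M$ elements. Equip it with all its invariant binary relations and apply Theorem~\ref{thm:zhuk}. Each variable uses one factor, and the system is transported by putting fixed elements in the other factors.
\end{proof}

\subsection{Controlled variables}

Until the end of Section~\ref{sect:order}, let $\mA$ be a tower template with finite signature that is a model-complete core and has a pseudo-Siggers polymorphism. Let $r\geq3$ bound the arities of its relations. Number the kinds $1,\dots,K$ so that kinds of earlier sorts come first.

In the instances we consider, every variable has a sort and a tuple of \emph{parent variables}, to which it is linked by the parent constraints. Every address of a variable therefore names an ancestor variable.

\begin{defi}
A \emph{$j$-instance} is such an instance together with a set of \emph{controlled} variables, closed under parents, each with a non-empty finite set $Q_v$. The domain $D_v$ consists of the elements of the sort of $v$ whose ancestor lies in $Q_u$ at every address that names a controlled variable $u$. We require the following.
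\begin{itemize}
\item If $v$ is controlled, then $D_v=Q_v$ and its elements have kind at most $j$. Either $|Q_v|=1$, or $Q_v$ lies in a single fibre of kind $j$.
\item If $v$ is not controlled, then all elements of $D_v$ have kind greater than $j$.
\item Each constraint is a relation of $\mA$, an equality, or an arbitrary binary relation between controlled variables.
\end{itemize}
The instance has \emph{width $N$} if $|Q_v|\leq N$ for all controlled $v$. A $6$-ary operation of the instance is \emph{Siggers on the controlled variables} if it is idempotent and Siggers on each $Q_v$.
\end{defi}

Operations commute with the parent maps, because they preserve the parent constraints. So an operation that preserves given subsets of the $Q_v$ restricts to the instance with these smaller sets.

We prove the following statement by downward induction on $j$.
\begin{quote}
$(S_j)$\quad There is an $h$ such that every $j$-instance of width $1$ with an $h$-system has a solution.
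\end{quote}
The statement $(S_K)$ is trivial, since all variables are then controlled. The statement $(S_0)$ is the correctness of our algorithm.

\section{Lifting Through Finite Fibres}\label{sect:finite}

\begin{prop}\label{prop:lift}
Assume $(S_j)$. For every $N$ there is an $h_N$ with the following property. A $j$-instance of width $N$ has a solution if it has an $h_N$-system and an operation that is Siggers on the controlled variables.
\end{prop}

The proof occupies this section. It is by induction on $N$, and the case $N=1$ is $(S_j)$.

\subsection{Types and product instances}

Let $H\leq G$ be the copy of $\Aut(\Q;<)$ that acts on the rational coordinates of all kinds greater than $j$. For a $j$-instance $I$, the group $H$ fixes each $Q_v$ pointwise and preserves all domains and constraints. A \emph{type} on a set $W$ of variables is an $H$-orbit of $\prod_{v\in W}D_v$. Let $L(W)$ be the set of these types. Its size is bounded in terms of $|W|$ and $N$.

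An $n$-ary operation is \emph{canonical} if the type of its output depends only on the types of its $n$ inputs. It then acts on each $L(W)$. By Theorem~\ref{thm:ramsey}, applied to $H^n$, every operation agrees on the controlled variables with a canonical one.

A \emph{base} is a family $X$ of finite sets $X_v\subseteq D_v$, closed under the parent maps, with $X_v=Q_v$ for controlled $v$. The instance $I\times X$ has variables $(v,b)$ for $b\in X_v$, and parents are taken componentwise. Each constraint on $v_1,\dots,v_k$ is imposed on $(v_1,b_1),\dots,(v_k,b_k)$ for every satisfying assignment $v_l\mapsto b_l$ from $X$. The variable $(v,b)$ is controlled if $v$ is, with a set $Q_{v,b}\subseteq Q_v$ specified in each application.

A solution of $I\times X$ is a unary operation defined on $X$. Up to $H$ there are finitely many solutions for each $X$. So if solutions exist for all $X$, K\"onig's lemma gives a unary operation $\varphi$ of $I$ with $\varphi_v(b)\in Q_{v,b}$, and we may take $\varphi$ canonical. If all the solutions send the tuples of two given types into one type, then so does $\varphi$.

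\subsection{Removing semilattice pairs}

Call an algebra \emph{thin} if no binary term $t$ satisfies $t(a,c)=t(c,a)=c$ for distinct elements $a,c$. Consider the identities
\begin{equation}\label{eq:band}
t(x,t(x,y))=t(x,y)=t(t(x,y),x).
\end{equation}
If $t$ satisfies them and $c=t(a,b)\neq a$, then $t(a,c)=t(c,a)=c$. In a thin algebra such a term is therefore the first projection. The next lemma is Bulatov's iteration argument; see~\cite{Brady}.

\begin{lem}\label{lem:iter}
Let $t_0$ be a binary term of a finite idempotent algebra. There is a term $t$ satisfying \eqref{eq:band} with the following property: if $C\subseteq D$, the set $D$ is closed under $t_0$, and $t_0(C,D)\cup t_0(D,C)\subseteq C$, then $t(D,C)\subseteq C$. A thin finite idempotent algebra with a Siggers term has a cube term.
\end{lem}
\begin{proof}
Iterate $t_0$ in its second argument to obtain $f$ with $f(x,f(x,y))=f(x,y)$. Put $g(x,y)=f(x,f(y,x))$. For $z=g(x,y)$ we have $f(x,z)=z$, so $g(z,x)=f(z,z)=z$. Iterating $g$ in its second argument gives a term $t$ satisfying the first identity in \eqref{eq:band}. Since $t(x,y)$ has the form $g(x,y')$, it also satisfies the second. The inclusion follows by tracing the construction.

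Suppose that $(C,D)$ is a blocker, and let $i$ be its position for the Siggers term. The two sides of the Siggers identity have different variables at position $i$. Rename the one on the left to $x$ and the other two variables to $y$. This defines $t_0$ with $t_0(C,D)\cup t_0(D,C)\subseteq C$. Then $t(d,c)\neq d$ for $d\in D\setminus C$ and $c\in C$, so the algebra is not thin. Now apply Theorem~\ref{thm:alg}.
\end{proof}

\begin{lem}\label{lem:round}
Let $N\geq2$, and suppose that Proposition~\ref{prop:lift} holds for $N-1$. Let $I$ be a $j$-instance of width $N$ with an $h$-system, where $h\geq h_{N-1}+2$. Let $s$ be an operation that is Siggers on the controlled variables, and let $t$ be a term in $s$ that satisfies \eqref{eq:band} on every $Q_v$.

Then the sets $Q_v$ can be replaced by subsets $Q'_v$ such that the new instance has an $(h-1)$-system and an operation $s''$ that is Siggers on the controlled variables. Moreover:
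\begin{enumerate}
\item $Q'_v\neq Q_v$ whenever $t$ is not the first projection on $Q_v$;
\item on all the other sets $Q'_v$, the operation $s''$ is given by one and the same term in $s$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Sigma$ be the system.

\emph{Step 1: removing left identities.} Call $z\in Q_v$ a left identity if $t(z,\cdot)$ is the identity on $Q_v$. If $z=t(a,b)$ is a left identity, then $z=t(z,a)=a$, and hence $b=t(a,b)=z$. So $Q_v$ has at most one left identity $z_v$, and $t(a,b)=z_v$ only if $a=b=z_v$.

Put $E_v=Q_v$ if there is no left identity. Put $E_v=\{z_v\}$ if $\Sigma(v)=\{z_v\}$. In the remaining case put $E_v=Q_v\setminus\{z_v\}$. For each $v$ in the last case, condition $\Sigma$ on a value of $v$ other than $z_v$. Combining all these conditioned systems by nested applications of $t$ gives an $(h-1)$-system $\Sigma'$ with $\Sigma'(v)\subseteq E_v$ for all controlled $v$.

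Let $\cC$ be the clone of terms in $s$ that preserve every $E_v$. It contains $t$, $t(s(\bar x),y)$ and $t(y,s(\bar x))$. Suppose that its action on $\prod_vE_v$ has a homomorphism $\xi$ to the projections. If $\xi(t)$ is the first projection, then $\xi$ sends $t(s(\bar x),y)$ to one of the variables in $\bar x$, since identifying these variables yields $t$. This contradicts the Siggers identity in $\bar x$. The other case is symmetric. So $\cC$ contains an operation $s'$ that is Siggers on every $E_v$.

Shrink each $E_v$ to the subuniverse generated by $\Sigma'(v)$ under $\cC$. Enlarge $\Sigma'$ by finitely many images under $\cC$ so that $\Sigma'(v)=E_v$. Let $I'$ be the instance with the sets $E_v$. For $b\in E_v$ we have $|t(b,E_v)|<N$. Indeed, either $E_v$ is a singleton, or $t(b,\cdot)$ is a retraction of $Q_v$ other than the identity.

\emph{Step 2: retracting.} Suppose that $t$ is not the first projection on $E_w$. Choose distinct $a,c\in E_w$ with $t(a,c)=c$. Then $t(\cdot,c)$ is not injective on $E_w$. For a base $X$, consider $I'\times X$ with
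\[Q_{w,b}=\{t(b,c)\},\qquad Q_{v,b}=t(b,E_v)\quad(v\neq w).\]
It has width $N-1$. The maps $\bar x\mapsto t(b,s'(\bar x))$ at the variables $(v,b)$ form an operation that is Siggers on the controlled variables, by the first identity in \eqref{eq:band}. Condition $\Sigma'$ on $w\mapsto c$ and transport it by the maps $x\mapsto t(b,x)$. This gives an $(h-2)$-system for $I'\times X$, which therefore has a solution.

Hence $I'$ has a unary operation that is not injective on $E_w$. It is the identity on every $E_v$ on which $t$ is the first projection. Compose these operations over all such $w$, and take a power $e$ that is a retraction on every $E_v$. The sets $Q'_v=e(E_v)$, the operation $s''=e\circ s'$ and the system $e(\Sigma')$ are as required.
\end{proof}

\subsection{The thin case}

The following lemma turns a map with a parameter taken from a system into an actual operation.

\begin{lem}\label{lem:collapse}
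Assume $(S_j)$ with level $h_1$. Let $I$ be a $j$-instance with an $(h_1+r)$-system $\Sigma$. Let $g$ be a canonical binary operation that is the second projection on each $Q_v$. Let $|W|\leq r$, let $a\in\Sigma(W)$ have type $p$, and let $q,q'\in L(W)$ satisfy $g(p,q)=g(p,q')$. Then $I$ has a canonical unary operation that is the identity on each $Q_v$ and identifies $q$ with $q'$.
\end{lem}
\begin{proof}
Fix a base $X$, and let $Y_0$ consist of the elements $g(a_v,b)$ for $v\in W$ and $b\in X_v$. By Theorem~\ref{thm:ramsey} there is a finite $\Gamma\subseteq H$ with the following property. For every colouring of the tuples of type $g(p,q)$ with $|L(W)|$ colours, some $\delta\in\Gamma$ makes all such tuples from $\delta Y_0$ monochromatic. Let $Y$ be a base containing all the sets $\delta Y_0$.

Let $J$ be the disjoint union of $I\times Y$ and of one copy of $I\times X$ for each $\delta\in\Gamma$. Write $(v,b,\delta)$ for the variables of that copy. Use $Q_{v,b}=\{b\}$ everywhere, and add the equalities
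\[(v,b,\delta)=(v,\delta g(a_v,b))\qquad(v\in W,\ b\in X_v,\ \delta\in\Gamma).\]
Transport $\Sigma_a$ to $J$ by giving $(v,b)$ the value $b$ and $(v,b,\delta)$ the value $\delta g(x_v,b)$, where $x$ ranges over $\Sigma_a$. The equalities hold because $x_v=a_v$ on $W$. So $J$ is a $j$-instance of width $1$ with an $h_1$-system, and it has a solution.

Colour each tuple from $Y$ of type $g(p,q)$ by the type of its image under this solution, and choose $\delta$ for this colouring. On the copy indexed by $\delta$, the solution sends all tuples of type $q$ or $q'$ into one type. Since $X$ was arbitrary, the required operation exists.
\end{proof}

\begin{lem}\label{lem:thin}
Assume $(S_j)$. For every $N$ there is an $h$ with the following property. Let $I$ be a $j$-instance of width $N$ with an $h$-system and an operation $s$ that is Siggers on the controlled variables. If all the algebras $(Q_v;s)$ are thin, then $I$ has a solution.
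\end{lem}
\begin{proof}
In this proof $W$ ranges over the sets of at most $r$ variables. Among the canonical unary operations that are the identity on each $Q_v$, choose $e$ minimising $\sum_W|e(L(W))|$. After passing to a power, $e$ is a retraction of each $L(W)$.

Let $\cC$ consist of the canonical operations whose values have types in the sets $e(L(W))$ and that are idempotent on these sets. Every canonical operation $f$ that is idempotent on the $Q_v$ agrees there with a member of $\cC$. To see this, note that $x\mapsto ef(x,\dots,x)$ permutes each $e(L(W))$ by minimality. Following $ef$ by a suitable power of this map gives a member of $\cC$.

Apply $e$ to the system, and enlarge the result by finitely many images under $\cC$. We obtain an $h$-system $\Sigma$ such that the set $B_W$ of types occurring in $\Sigma(W)$ is a subuniverse of $(e(L(W));\cC)$ for each $W$.

We claim that some member of $\cC$ is Siggers on all the sets $B_W$. Otherwise, by Theorem~\ref{thm:alg}, a subalgebra $B$ of some $B_W$ maps onto a two-element algebra of projections. The product of the algebras $(Q_v;s)$ is thin, so it has a cube term by Lemma~\ref{lem:iter}. Choose $c\in\cC$ that acts as this term on the $Q_v$. On the two-element quotient of $B$ it is a projection, say the $i$th. The cube identity for position $i$ yields a binary $g\in\cC$ that is the second projection on each $Q_v$ and the first projection on the quotient of $B$.

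For $p\in B$, the map $g(p,\cdot)$ sends $B$ into one class of the quotient. So it identifies two distinct types $q,q'\in B$. Lemma~\ref{lem:collapse} gives an operation $\varphi$ that identifies them too. Then $e\varphi e$ contradicts the choice of $e$, and the claim follows.

Consider the instance with variables $W$ and domains $B_W$ whose constraints require compatibility under restriction. Its domains have size bounded in terms of $N$. It has an idempotent Siggers operation by the claim, and an $\lfloor h/r\rfloor$-system by transport. For large $h$ it has a solution by Corollary~\ref{cor:zhuk}.

The chosen types prescribe how to compare any two rational coordinates on which $H$ acts. Since $r\geq3$, these comparisons form a weak linear order. Realising it in $\Q$ gives an assignment to $I$ that has the chosen type on every $W$. This assignment satisfies all constraints.
\end{proof}

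\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Suppose that some $(Q_v;s)$ is not thin, and let $m$ be the largest size of such an algebra. Choose one of size $m$. Lemma~\ref{lem:iter}, applied to the product of all the $(Q_v;s)$, gives a term $t$ that satisfies \eqref{eq:band} everywhere and is not the first projection on the chosen algebra. Apply Lemma~\ref{lem:round}.

Thin algebras stay thin, and every algebra isomorphic to the chosen one shrinks. Isomorphic algebras that do not shrink remain isomorphic. So either $m$ decreases, or the number of isomorphism types of non-thin algebras of size $m$ decreases. After a number of rounds bounded in terms of $N$, all algebras are thin. Each round lowers the level of the system by one. If $h_N$ is large enough, Lemma~\ref{lem:thin} then gives a solution, which also solves the original instance.
\end{proof}

In a $(j-1)$-instance of width $1$, call a variable \emph{active} if its domain contains an element of kind $j$. The parents of an active variable are controlled, so its domain is a single fibre of kind $j$.

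\begin{cor}\label{cor:finite}
If the fibres of kind $j$ are finite, then $(S_j)$ implies $(S_{j-1})$.
\end{cor}
\begin{proof}
Declare the active variables controlled, with their fibres as the sets $Q_v$. By Theorem~\ref{thm:bap}, there are polymorphisms $s,u,v$ of $\mA$ that satisfy \eqref{eq:sig} and fix the union of all the controlled domains. Then $s$ preserves each of these fibres and is Siggers on it. Apply Proposition~\ref{prop:lift}.
\end{proof}

\section{Lifting Through Ordered Fibres}\label{sect:order}

Assume now that the fibres of kind $j$ are copies of $\Q$, and let $O$ be the orbit of their parent tuples. For $\alpha\in\Aut(\Q;<)$, let $\hat\alpha\in G$ apply $\alpha$ to the coordinates of kind $j$ only.

\subsection{Uniform operations}

A polymorphism $F$ that fixes the entries of $p\in O$ induces an operation $F_{[p]}$ on the fibre above $p$, which we identify with $\Q$. Call a map $f$ from a finite subset of $\Q^n$ to $\Q$ \emph{uniform} if the following holds. For every finite set $Z$ of elements of kinds less than $j$, there is a polymorphism $F$ that fixes $Z$ and is such that $F_{[p]}$ extends $f$ for all $p\in O$ with entries in $Z$.

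Let $\cD$ be the set of operations on $\Q$ all of whose finite restrictions are uniform. It is a closed clone, and the maps $\hat\alpha$ show that it contains $\Aut(\Q;<)$.

\begin{lem}\label{lem:uniform}
The clone $\cD$ contains one of $\min$, $\mi$, $\mx$, $\lele$ or the dual of one of them.
\end{lem}
\begin{proof}
We use the following observation. Suppose that for each $Z$ we have polymorphisms that fix $Z$, and that we colour each $p\in O$ with entries in $Z$ by one of a fixed finite set of properties of the operations induced above $p$. Then one colour can be achieved, for every $Z$, at all such $p$ simultaneously.

Indeed, start from a sufficiently large set $Z'$ and use Theorem~\ref{thm:ramsey} to find $g\in G$ with $gZ\subseteq Z'$ such that the tuples from $gZ$ have one colour. We can choose $g$ so that it does not change coordinates of kind $j$, and conjugate the polymorphisms by $g$. A colour that works for $Z$ works for its subsets, so some colour works for all $Z$.

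First, every uniform map $f$ extends to a member of $\cD$. It suffices to extend $f$ to one more argument $\bar x$. Colour $p$ by the position of $F_{[p]}(\bar x)$ relative to the finite image of $f$, and apply the observation. Since $G$ acts independently on the fibres, we can then move these values to one rational while fixing the image of $f$.

Next, let $X\subseteq\Q$ be finite. For each $Z$ take $s,u,v$ from Theorem~\ref{thm:bap}. Colour $p$ by two order types: that of the values of $s_{[p]}$ on $X^6$, and the joint one of the values of $u_{[p]}s_{[p]}$ and $v_{[p]}s_{[p]}$ on $X^6$. Apply the observation, and again adjust each fibre by $G$. This yields uniform maps that satisfy \eqref{eq:sig} on $X$, and they extend to members of $\cD$. By compactness, $\cD$ has a pseudo-Siggers operation.

Finally, $\cD$ has no constant operation, because the endomorphisms of the core $\mA$ are injective. Now apply Theorem~\ref{thm:bk}.
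\end{proof}

\subsection{Fixing the order}

\begin{prop}\label{prop:order}
If the fibres of kind $j$ are copies of $\Q$, then $(S_j)$ implies $(S_{j-1})$.
\end{prop}
\begin{proof}
The dual cases are symmetric, so assume that $\cD$ contains $\min$, $\mi$, $\mx$ or $\lele$. Let $I$ be a $(j-1)$-instance of width $1$ with an $h$-system $\Sigma$, where $h$ is large. Whenever we use a member of $\cD$, we mean a polymorphism that fixes the values of the controlled variables and realises it on the finitely many coordinates involved.

We maintain a set of \emph{frozen} active variables, which is initially empty. Each frozen variable has a single value in $\Sigma$. Its coordinate is smaller than every coordinate that an unfrozen active variable takes in $\Sigma$. We show how to replace $\Sigma$ by a system \emph{of the same level} with more frozen variables. Once all active variables are frozen, we declare them controlled and apply $(S_j)$.

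Let $c$ be the least coordinate taken by an unfrozen active variable, say by $w$. Let $\Sigma_w$ be $\Sigma$ conditioned on this value of $w$. Let $\Sigma'=\hat\alpha\Sigma$, where $\alpha$ fixes the frozen coordinates and $\alpha(c)>c$.

Define an instance $J$ like a product instance. Its variables are the pairs $(v,b)$ with $b\in\Sigma'(v)$, and each constraint of $I$ is copied along the assignments to its variables that belong to $\Sigma'$. Control $(v,b)$ as follows, where $b[c]$ is the element with coordinate $c$ in the fibre of $b$.
\begin{itemize}
\item If $v$ is controlled or frozen, put $Q_{v,b}=\{b\}$.
\item If $v=w$, put $Q_{v,b}=\{b[c]\}$.
\item For every other active $v$, put $Q_{v,b}=\{b,b[c]\}$.
\end{itemize}
For unfrozen active $v$ and $b,b'\in\Sigma'(v)$, add the constraint that $(v,b)$ has coordinate $c$ if and only if $(v,b')$ does. Then $J$ is a $j$-instance of width $2$.

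A solution $\psi$ of $J$ transports $\Sigma'$ to an $h$-system for $I$ by the maps $b\mapsto\psi(v,b)$. In this system the frozen variables keep their values. Every other active variable either always has coordinate $c$ or always has a larger coordinate, and $w$ is of the first kind. So it suffices to solve $J$.

\medskip
\emph{Case 1: $\cD$ contains $\min$, $\mi$ or $\mx$.} Consider the partial operation
\[f(x,y)=\begin{cases}x&\text{if }x\leq c,\\ y&\text{if }x>c\text{ and }y>c.\end{cases}\]
Its finite restrictions are uniform. To see this, move the first arguments $x\leq c$ below all second arguments, and the remaining first arguments above them. Then apply $\min$, $\mi$ or $\mx$, followed by an automorphism. Transporting $\Sigma_w$ by the maps $x\mapsto f(x,b)$ at the variables $(v,b)$ gives an $(h-1)$-system for $J$.

To construct an operation of $J$, choose $g\in\cD$, a Boolean operation $\omega$ and a rational $c'$ from one row of the following table. Here $\alpha$ is the map used in the definitions of $\mi$ and $\mx$.
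\[
\begin{array}{c|c|c}
g&\omega&c'\\ \hline
\min(x,y)&x\vee y&c\\
\mi(x,y)&x\wedge y&\alpha(c)\\
\mx(\mx(x,y),\alpha(z))&x\oplus y\oplus z&\alpha(\alpha(c))
\end{array}
\]
Let $y>c$, let $\bar x$ have entries in $\{c,y\}$, and read $c$ as true and $y$ as false. By the definitions, $g(\bar x)=c'$ if $\omega(\bar x)$ is true, and $g(\bar x)>c'$ otherwise. Moreover, for $a<c$ the value $g(a,\dots,a)$ is smaller than $c'$ and increases strictly with $a$.

Hence some $\delta\in\Aut(\Q;<)$ maps $c'$ to $c$, and maps $g(a,\dots,a)$ to $a$ for every frozen coordinate $a$. The maps $\bar x\mapsto f(\delta g(\bar x),b)$ at the variables $(v,b)$ form an operation of $J$. It acts as $\omega$ on each two-element set $Q_{v,b}$. Each choice of $\omega$ generates a Siggers operation, so Proposition~\ref{prop:lift} gives a solution of $J$.

\medskip
\emph{Case 2: $\cD$ contains $\lele$.} Before the first freezing step, we make the following preparation. For each pair of active variables that can take different coordinates in $\Sigma$, condition $\Sigma$ on such an assignment. Combine all these systems by nested applications of the injection $\lele$. This lowers the level by two, once. Afterwards, any two active variables either always have equal coordinates or never do. We maintain this property.

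Let $U$ be the set of active variables whose coordinate always equals that of $w$. In $\Sigma_w$, these have coordinate $c$, and all other unfrozen active variables have larger coordinates. Shrink $Q_{v,b}$ to $\{b[c]\}$ for $v\in U$, and to $\{b\}$ for the other active variables. Now $J$ has width $1$.

Translate the first argument of $\lele$ so that its threshold is $c$. Let $x$ and $y$ be assignments from $\Sigma_w$ and $\Sigma'$ to a set of variables closed under parents. On the active variables they have the same equalities between coordinates. So $\lele(x,y)$ places the frozen variables and $U$ first, ordered as in $x$, and then the other active variables, ordered as in $y$. This is the order type of the coordinates prescribed by the sets $Q_{v,y_v}$. Therefore some $\hat\delta$ moves the coordinates of kind $j$ in $\lele(x,y)$ to the prescribed ones.

The resulting value of a variable $v$ depends only on $x_v$ and $y_v$, since $\hat\delta$ leaves coordinates of other kinds unchanged. We may assume that $h-1$ is at least the number of ancestors of the variables in any constraint. Thus these values satisfy all constraints, and they transport $\Sigma_w$ to a system for $J$ of the same level. By $(S_j)$, the instance $J$ has a solution. The new system for $I$ has the same equalities between active coordinates as the old one, as required.
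\end{proof}

\section{The Dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:core}, we may assume that $\mA$ is a model-complete core. Given an instance, discard the unconstrained variables and assign to each remaining variable the sort required by its constraints, rejecting in case of conflict. Add ancestor variables. This increases the size by a constant factor and produces a $0$-instance, with $n$ variables say.

A solution involves at most $n$ rational coordinates. By applying one automorphism of $(\Q;<)$ to all of them, we can move it into the set $A_n$ of elements whose ancestors have all their rational coordinates in $\{1,\dots,n\}$. This set has polynomial size. In particular, $\Csp(\mA)$ is in NP. If $\mA$ has no pseudo-Siggers polymorphism, then $\Csp(\mA)$ is NP-complete by Theorem~\ref{thm:bap}.

Otherwise, Corollary~\ref{cor:finite} and Proposition~\ref{prop:order} give $(S_0)$ by downward induction from $(S_K)$. Let $h$ be the level in $(S_0)$. Start with all partial solutions on at most $h$ variables with values in $A_n$. Repeatedly delete any partial solution that violates one of the two conditions in the definition of an $h$-system. The second condition is a system of linear equations over $\mathbb Z$ of polynomial size, so the procedure runs in polynomial time. Accept if no set becomes empty.

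The restrictions of a solution in $A_n$ are never deleted, so satisfiable instances are accepted. If the algorithm accepts, it has found an $h$-system, and $(S_0)$ gives a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:atoms}]
Let $S_1=\Q$. Let the fibre of $S_2$ above $p\in\Q^d$ be the set of $\lambda\in\Lambda$ such that $(\lambda,p)$ belongs to $\mA$. The relations of $\mA$ on $S_2$, together with the sorts and the parent maps, form a tower template $\mA^+$. Clearly $\Csp(\mA)$ reduces to $\Csp(\mA^+)$.

Conversely, every rational is the first rational entry of some element of $\mA$. So a variable of sort $S_1$ can be represented by the first entry of a variable ranging over $\mA$. The parent constraints then become the equality tests assumed in the theorem. The two problems are polynomial-time equivalent, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Future Work}

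The next step towards the conjecture is to remove the parent maps from the signature. A polymorphism may then separate two elements with the same rational coordinate according to their finite labels. The minimal coordinates no longer carry one of the three Boolean operations used in Section~\ref{sect:order}. We ask whether cohomological consistency over the sample nevertheless solves the CSP of every structure definable with ordered atoms whose core has a pseudo-Siggers polymorphism.

It would also be interesting to allow other fibres for which a classification is known, such as homogeneous trees, graphs or partial orders. Section~\ref{sect:finite} uses the later levels only through statement $(S_j)$, Ramsey theory and the gluing of types, so we expect it to remain applicable there.

\end{document}
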